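\documentclass[11pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{assumption}{Assumption}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathrm F}
\newcommand{\bM}{\mathbf M}
\newcommand{\bY}{\mathbf Y}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\bw}{\mathbf w}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\by}{\mathbf y}
\newcommand{\bz}{\mathbf z}
\newcommand{\one}{\mathbf 1}
\newcommand{\tO}{\widetilde O}

\title{\bf Estimating stochastically transitive matrices via Fisher scoring: a faster rate and a low-degree barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Strong stochastic transitivity is the standard nonparametric model for pairwise comparisons. With about one comparison per pair of $n$ items, the matrix of winning probabilities can be estimated with squared Frobenius error $n$, up to logarithmic factors. The best known polynomial-time guarantee is $n^{7/6}$, and it has been open for a decade whether a gap is unavoidable. We construct a polynomial-time estimator with error $n^{9/8}$, up to logarithmic factors, by alternating Fisher-scoring steps on a separable surrogate likelihood. Its analysis isolates a configuration in which the scoring weights are hard to learn. From this configuration we prove that every estimator that is a polynomial of degree at most $n^{1/12000}$ in the outcomes has risk at least $n^{1+1/320}$. Thus $7/6$ is not the computational exponent, but a polynomial gap does exist in the low-degree model of computation.
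\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Pairwise comparisons are collected in sports, consumer research, peer grading and the evaluation of language models. Such data form a directed network in which the probability of an edge depends on the latent ranks of its endpoints. The same structure appears in crowdsourcing, where the chance of a correct answer increases with the ability of the worker and the ease of the task \cite{SBW21}.

Parametric models such as that of Bradley and Terry now have a detailed theory \cite{FHLX,HLX}. Strong stochastic transitivity (SST) drops the parametric form and requires only that a better item be at least as likely to beat any given opponent. Shah, Balakrishnan, Guntuboyina and Wainwright \cite{SBGW} showed that this generality is almost free: the minimax squared Frobenius risk is of order $n$ up to logarithmic factors, as in the parametric case. Their estimator searches over all rankings, however, and they asked whether the same rate can be reached in polynomial time.

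A sequence of algorithms has narrowed the gap. Singular value thresholding and sorting by wins give error $n^{3/2}$ \cite{SBGW,CM}. Mao, Pananjady and Wainwright \cite{MPW} obtained $n^{5/4}$. Liu and Moitra \cite{LM} obtained $n^{7/6+o(1)}$, and Pilliat, Carpentier and Verzelen \cite{PCV24} obtained $n^{7/6}$ up to logarithmic factors. To our knowledge this is the best available exponent. In several neighboring problems a suspected gap turned out not to exist, namely when one of the two orderings is known \cite{LM,PCV23}, when monotonicity holds in one direction only \cite{PCV24}, and when the target is a single level set \cite{GCV}. The planted clique reduction of \cite{SBW19} concerns adaptation to easy instances. We know of no computational lower bound for the worst-case risk.

In this work we address both sides of the question. Our algorithm resembles the method of Lee and Xie \cite{LX} for contextual random dot product graphs, which builds on \cite{XX,WX}. They freeze the other vertices at preliminary estimates, so that a surrogate likelihood separates over vertices. They then update each vertex by Fisher scoring, refresh the plug-in quantities by least squares, and iterate. We describe our updates in these terms, with ranks as latent positions, and obtain error $n^{9/8}$ up to logarithmic factors. Hierarchical sorting by weighted row sums, with weights found by dimension reduction and a spectral step, is due to \cite{LM,PCV23,PCV24}, and our treatment of row and column effects adapts their ideas. The improvement comes from an inequality that bounds what the scores cannot see, the interaction between rows and columns, by a product of two quantities that they do control.

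The same inequality identifies the hard case. It consists of small corners hidden in an unknown sparse set of blocks. We add a monotone nuisance component that removes this set from the covariances between blocks, which are what the least-squares refresh uses. We then prove that no polynomial of degree $n^{1/12000}$ can compensate. This answers the question of \cite{SBGW} in the negative for low-degree estimators, the framework in which computational limits have been established for planted submatrices \cite{SW}, graphons \cite{LG} and clustering \cite{EGV}. Hiding a direction by matching moments is a familiar device \cite{DKS}. Here it has to be done along a totally ordered family of rows.

Section~\ref{sec:prelim} sets up the model and the surrogate likelihood, Section~\ref{sec:alg} describes the algorithm, and Section~\ref{sec:theory} states the two theorems. Section~\ref{sec:disc} discusses their limits. All proofs are in the supplementary material.

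\medskip\noindent\textbf{\textit{Notations}}: We write $[n]=\{1,\dots,n\}$ and use $\one$ for the all-ones vector. The Euclidean and spectral norms are $\|\cdot\|_2$, and the Frobenius norm is $\|\cdot\|_\F$. The \emph{range} of a finite array is its maximum minus its minimum. The \emph{normalized indicator} of a nonempty set is its indicator vector scaled to unit length. The letters $C,C_0$ denote absolute constants, and $x=\tO(y)$ means $x\le Cy(\log n)^C$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Background and setup}

Let $\mathcal M_n$ be the set of matrices in $[0,1]^{n\times n}$ that become nondecreasing in both indices after some permutation of the rows and some permutation of the columns. The position of a row or column after these permutations is its \emph{rank}. If several permutations work, we fix one choice.

The SST class $\mathcal S_n$ consists of the matrices $\bM\in[0,1]^{n\times n}$ with $M_{ij}+M_{ji}=1$ for which there is a ranking of the items such that $M_{ij}\ge M_{i'j}$ for all $j$ whenever $i$ is ranked above $i'$. Here $M_{ij}$ is the probability that $i$ beats $j$, and all comparisons are independent given $\bM$. Ordering the columns by the reversed ranking shows that $\mathcal S_n\subset\mathcal M_n$. Least squares over all permutations has risk $\E\|\widehat\bM-\bM\|_\F^2=\tO(n)$, both with one observation per pair and with a Poisson number of constant mean \cite{SBGW,MPW}.

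\subsection{The surrogate likelihood function}

Let $\bY$ be an unbiased observation of $\bM$, and denote their rows by $\by_i$ and $\mathbf m_i$. Let $\mathbf c$ be the row of $\bM$ that has a given rank $m$. We approximate nearby rows by $\mathbf c+x_i\bw$, where $x_i$ is a local latent position and the unit vector $\bw$ is a slope. The surrogate log-likelihood of a set $S$ of rows is
\begin{equation}\label{eq:sur}
\widetilde\ell(\mathbf x;\mathbf c,\bw)=-\frac12\sum_{i\in S}\|\by_i-\mathbf c-x_i\bw\|_2^2 .
\end{equation}
This has the form of the covariate term in \cite{LX}, with the columns acting as covariates. For fixed $(\mathbf c,\bw)$ it separates over rows, the Fisher information of $x_i$ is one, and a scoring step from zero gives $\langle\by_i,\bw\rangle-\langle\mathbf c,\bw\rangle$.

We never assume that this working model is correct. If $\bw\ge0$, then $\langle\mathbf m_i,\bw\rangle$ is nondecreasing in the rank of $i$, so the nuisance $\langle\mathbf c,\bw\rangle$ can be estimated by an order statistic. We therefore use
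\begin{equation}\label{eq:step}
\widehat x_i=\langle\by_i,\bw\rangle-\bigl(\text{the $m$th smallest of }\langle\by_1,\bw\rangle,\dots,\langle\by_n,\bw\rangle\bigr).
\end{equation}

\section{Computation algorithm}\label{sec:alg}

The input is an array of independent counts $A_{ij}\sim\mathrm{Poisson}(M_{ij}/2)$. Section~\ref{sec:theory} explains how comparisons yield such counts. After adding zero rows and columns, we may take $n$ to be a power of two. Put
\[
H=1+\log_2n,\qquad T=2H^2(3+16H^2),\qquad L=C_0TH^2,
\]
with $C_0$ sufficiently large. Assign each unit of each count to one of $T$ parts uniformly at random, and multiply the parts by $2T$. This gives $T$ independent matrices with independent entries and mean $\bM$, which we call \emph{copies}. Everything below is described for rows and is also done, transposed, for columns.

\subsection{Safeguarded Fisher-scoring step}

Each row has an \emph{address}, a dyadic subinterval of $[n]$ that is meant to contain its rank. Initially every address is $[n]$. The algorithm runs in rounds. At the start of a round, the rows that have the same address and received it in the same round form a \emph{cluster}. The \emph{survivors} of a cluster are its members that have not yet moved in the current round.

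A \emph{scoring step} for a cluster uses a unit vector $\bw\ge0$ and a copy independent of $\bw$. Let $m$ be the largest element of the lower half of the address, and compute \eqref{eq:step}. A survivor moves to the upper half of the address if $\widehat x_i>2L$, and to the lower half if $\widehat x_i<-2L$. Nothing is done if the address is a single point.

The \emph{scale} of a cluster $I$ is the power of two $a$ with $a/2<|I|\le a$. Clusters with the same address length, round of arrival and scale form a \emph{class}. The clusters of a class have disjoint addresses and are therefore ordered. A row is \emph{quiet} in a round if it survives the round and its cluster ends the round with more than $a/2$ survivors.

\subsection{Plug-in weights}\label{sec:weights}

Fix a row class $I_1<\dots<I_p$ of scale $a$ and a column class $J_1<\dots<J_q$ of scale $b$, frozen at the start of the round. Let $\mu_{kl}$ be the average of $\bM$ on $I_k\times J_l$. Set $\mu_{kl}=0$ if $k=0$ or $l=0$, and otherwise set $\mu_{kl}=1$ if $k=p+1$ or $l=q+1$. For $k\in[p]$, $l\in[q]$ and an interval $V\subset[q]$, define
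\[
h_{kl}=\mu_{k+1,l+1}-\mu_{k-1,l-1},\qquad d_{kl}=\mu_{k+1,l}-\mu_{k-1,l},\qquad D_k(V)=\min(a,b)\sum_{l\in V}d_{kl}.
\]
A hat denotes the same quantity computed from a copy.

\paragraph{Fixed weights.} Let $\eta=4L/\sqrt{ab}$. For $t\in\{2\eta,4\eta,8\eta,\dots\}$ with $t\le2$, define the \emph{layer}
\[
\mathcal B_t=\{(k,l):t\le\widehat h_{kl}<2t\}.
\]
The fixed weights of $I_k$ are the normalized indicators of the sets $J_l$, and of the nonempty sets $\bigcup\{J_l:(k,l)\in\mathcal B_t\}$, one for each layer.

\paragraph{Refreshed weights.} Call $V$ \emph{heavy} for $I_k$ if $\widehat D_k(V)>4L$, and \emph{light} otherwise. Cut $[q]$ into consecutive initial intervals of length $s_0=\max(1,a/b)$, the last possibly shorter. Repeatedly bisect, as evenly as possible, every heavy interval with more than one element. From the resulting partition, delete the light initial intervals of full length $s_0$, and call the remaining family $\mathcal V_k$. Let $\bu_V$ be the normalized indicator of $J_V=\bigcup_{l\in V}J_l$.

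Given a copy and the current survivors $S$ of $I_k$, maximize \eqref{eq:sur} jointly in $(\mathbf x,\mathbf c,\bw)$, with $\bw$ restricted to the span of $\{\bu_V:V\in\mathcal V_k\}$. This amounts to finding a leading right singular vector $\bv$ of the matrix $(\langle\by_i,\bu_V\rangle)_{i\in S,V\in\mathcal V_k}$ after centering its columns. The refreshed weight is $\sum_V|v_V|\bu_V$. The refresh is skipped if $S$ or $\mathcal V_k$ is empty.

\medskip\noindent\textbf{Algorithm 1 (Alternating Fisher scoring).} Run $2H^2$ rounds. In each round do the following for all pairs of a row class and a column class, and for both rows and columns.
\begin{enumerate}
\item \emph{Plug-in.} From one new copy, compute the layers and the families $\mathcal V_k$.
\item \emph{Fixed weights.} On one new copy, perform a scoring step for every cluster and each of its fixed weights.
\item \emph{Refreshed weights.} Repeat $8H^2$ times: compute all refreshed weights from one new copy, and perform their scoring steps on another.
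\item \emph{Denoising.} Restrict one new copy to the quiet rows and quiet columns of the two classes. List them in the order of their clusters, and prepend zero rows and columns to obtain an $n\times n$ array. In the orthonormal Haar basis on dyadic squares, set to zero all coefficients of absolute value at most $2L$. Use the result, clipped to $[0,1]$, to fill the entries of $\widehat\bM$ in these rows and columns that are still empty.
\end{enumerate}
The algorithm uses $T$ copies and runs in polynomial time.

\section{Theoretical properties}\label{sec:theory}

For the upper bound we use Poisson sampling, as in \cite{MPW,PCV23,PCV24}.

\begin{assumption}[Poisson design]\label{as:poi}
We observe independent counts $A_{ij}\sim\mathrm{Poisson}(M_{ij}/2)$ for $i,j\in[n]$.
\end{assumption}

This covers a tournament in which each pair is compared a $\mathrm{Poisson}(1)$ number of times. Assign each comparison of $i$ and $j$ to $(i,j)$ or $(j,i)$ by a fair coin, and let $A_{ij}$ count those assigned to $(i,j)$ and won by $i$. The diagonal can be simulated because $M_{ii}=1/2$.

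\begin{theorem}\label{thm:upper}
Under Assumption~\ref{as:poi}, the output of Algorithm 1 satisfies
\[
\sup_{\bM\in\mathcal M_n}\E\|\widehat\bM-\bM\|_\F^2=\tO(n^{9/8}).
\]
\end{theorem}

The theorem applies to tournaments and also to the crowdsourcing model with two unrelated orderings. Next, we show that low-degree estimators cannot lower the exponent to one, even with many more comparisons.

\begin{assumption}[Bounded design]\label{as:bdd}
Each pair of items is compared a fixed number of times. This number may depend on the pair and is at most $n^{1/12000}$.
\end{assumption}

\begin{theorem}\label{thm:lower}
For every sufficiently large $n$, there is a prior on $\mathcal S_n$ with the following property. Under any design satisfying Assumption~\ref{as:bdd}, if every entry of $\widehat\bM$ is a polynomial of degree at most $n^{1/12000}$ in the binary outcomes, then
\[
\E\|\widehat\bM-\bM\|_\F^2\ge n^{1+1/320},
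\]
where the expectation is over the prior and the outcomes.
\end{theorem}

The coefficients of the polynomials may depend on the prior and the design. Theorem~\ref{thm:lower} therefore covers the round-robin design of \cite{SBGW}. It also covers the Poisson tournament conditionally on its design, which satisfies Assumption~\ref{as:bdd} with probability tending to one. In both cases the Bayes risk over all estimators is $\tO(n)$.

\section{Discussion}\label{sec:disc}

Fisher scoring with plug-in weights reduces the row and column effects within clusters to the minimax order $\tO(n)$. The entire excess in Theorem~\ref{thm:upper} comes from their interaction, and the prior in Theorem~\ref{thm:lower} places almost all of its unknown signal there. This is consistent with the absence of a gap when one ordering is known: the clusters on that side can then be taken to be singletons, and the interaction vanishes.

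Theorem~\ref{thm:lower} is unconditional, but it concerns polynomial estimators. Extending it to all polynomial-time algorithms rests on the low-degree heuristic, which is not a theorem, and we give no reduction from a standard hard problem. Under that heuristic, the computational exponent lies between $1+1/320$ and $9/8$. We do not determine its value and do not expect either endpoint to be sharp. Theorem~\ref{thm:upper} uses Poisson sampling to split the data. Its logarithmic factors are large, so it is a statement about rates and we make no numerical claims.

\bigskip
\begin{center}\Large Supplementary Material\end{center}
\appendix

\section{Preliminaries and Conventions}\label{app:conv}

Throughout, $n$ is sufficiently large. For a copy $\bY$, the entries of $\bY-\bM$ are independent and centered, with sub-exponential norm at most $CT$. By Bernstein's inequality, a fixed matrix $\mathbf W$ satisfies
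\begin{equation}\label{eq:conc}
|\langle\mathbf W,\bY-\bM\rangle|\le L\|\mathbf W\|_\F
\end{equation}
with probability at least $1-n^{-10}$. For a fixed set $S$ of rows and $K$ fixed unit vectors $\bu_V$ with disjoint supports, the matrix $\mathbf E=(\langle\by_i-\mathbf m_i,\bu_V\rangle)_{i\in S,V}$ also has independent centered entries of sub-exponential norm at most $CT$. Truncate them at $CT\log n$, recenter, and apply the norm bound for independent sub-Gaussian entries \cite[Theorem 4.4.5]{Ver}. With probability at least $1-n^{-10}$,
\begin{equation}\label{eq:op}
\|\mathbf E\|_2\le CT\log n\,\bigl(\sqrt{|S|}+\sqrt K+\sqrt{\log n}\bigr)\le L\bigl(\sqrt{|S|}+\sqrt K\bigr).
\end{equation}

The linear statistics needed from a copy, including $\widehat D_k(V)$ for all intervals $V$, are determined by the earlier copies. There are at most $n^5$ of them in total. Hence, with probability at least $1-n^{-4}$, \eqref{eq:conc} holds for all of them and \eqref{eq:op} holds at every refresh. Sections~\ref{app:score}--\ref{app:upper} work on this event. Its complement contributes at most $n^{-2}$ to the risk.

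\section{Proof Roadmap}

Section~\ref{app:score} shows that addresses are always correct and that the refreshed weights contract the variance of the survivors. Section~\ref{app:rem} splits the error of a block-constant approximation into main effects and an interaction, and bounds each. Section~\ref{app:upper} assembles these bounds into Theorem~\ref{thm:upper}. Section~\ref{app:prior} constructs the prior, and Section~\ref{app:lower} bounds its cumulants and proves Theorem~\ref{thm:lower}. The last two sections can be read independently and have their own notation.

\section{Analysis of the Scoring Steps}\label{app:score}

\begin{lemma}\label{lem:valid}
The address of every row contains its rank at all times. After a scoring step with weight $\bw$, the numbers $\langle\mathbf m_i,\bw\rangle$ of the survivors lie in an interval of length $8L$.
\end{lemma}

\begin{proof}
We argue by induction over the steps. A one-point address holds at most one row, so suppose the address is longer. Let $f_i=\langle\mathbf m_i,\bw\rangle$, and let $f_*$ be its value at the row of rank $m$. Since $f_i$ is nondecreasing in the rank, $f_*$ is the $m$th smallest value. Order statistics are $1$-Lipschitz in the maximum norm, so \eqref{eq:conc} gives $|\widehat x_i-(f_i-f_*)|\le2L$. A row that moves up thus has $f_i>f_*$ and rank above $m$. A row that moves down has rank below $m$. A survivor has $|f_i-f_*|\le4L$.
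\end{proof}

Fix a round and a pair of classes as in Section~\ref{sec:weights}. We have $pa\le2n$ and $qb\le2n$. By Lemma~\ref{lem:valid}, the order of the clusters agrees with the true ranks. Consequently the range of $\bM$ on $I_k\times J_l$ is at most $h_{kl}$. Telescoping along diagonals and along columns gives
\begin{equation}\label{eq:tele}
\sum_{k,l}h_{kl}\le2(p+q),\qquad \sum_kd_{kl}\le2 .
\end{equation}
For $i\in I_k$ and $S\subset I_k$, put
\[
\bz_i=(\langle\mathbf m_i,\bu_V\rangle)_{V\in\mathcal V_k},\qquad
\Gamma_k(S)=\min_{\mathbf c}\sum_{i\in S}\|\bz_i-\mathbf c\|_2^2 .
\]

\begin{lemma}\label{lem:refresh}
The set $I_k'$ of survivors of $I_k$ at the end of the round satisfies
\[
\Gamma_k(I_k')\le1+96HL^2(a+|\mathcal V_k|).
\]
\end{lemma}

\begin{proof}
Consider one refresh, with survivors $S$. Let $\bZ$ be the matrix with rows $\bz_i$, $i\in S$, listed by rank and with its columns centered. Each column is nondecreasing. Let $\mathbf e_j^+$ and $\mathbf e_j^-$ be the normalized indicators of the top $j$ and the bottom $j$ rows. If the $j$th largest entry of a column $\bz$ is positive, it is at most $j^{-1/2}\langle\mathbf e_j^+,\bz\rangle$. The analogous bound holds for negative entries. Summing squares gives
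\[
\Gamma_k(S)=\|\bZ\|_\F^2\le\sum_{j\le|S|}\frac{\|\bZ^\top\mathbf e_j^+\|_2^2+\|\bZ^\top\mathbf e_j^-\|_2^2}{j}\le2H\|\bZ\|_2^2 .
\]
The computed singular vector satisfies $\|\bZ\bv\|_2\ge\|\bZ\|_2-2\|\mathbf E\|_2$. By Chebyshev's sum inequality, $\bZ^\top\bZ$ has nonnegative entries. Hence the entrywise absolute value $\bv_+$ of $\bv$ satisfies
\[
\|\bZ\bv_+\|_2^2\ge\|\bZ\bv\|_2^2\ge\frac{\Gamma_k(S)}{4H}-4\|\mathbf E\|_2^2 .
\]

Let $S'\subset S$ be the survivors after the scoring steps. Their centered sum of squares along $\bv_+$ is at most $16L^2a$ by Lemma~\ref{lem:valid}. In the orthogonal complement it is at most that of $S$, which equals $\Gamma_k(S)-\|\bZ\bv_+\|_2^2$. With \eqref{eq:op}, this yields
\[
\Gamma_k(S')\le\Bigl(1-\frac1{4H}\Bigr)\Gamma_k(S)+24L^2(a+|\mathcal V_k|).
\]
Initially $\Gamma_k\le n^2$. The claim follows after $8H^2$ iterations, since $e^{-2H}\le n^{-2}$.
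\end{proof}

\section{Block Decomposition and Remainder Bounds}\label{app:rem}

Call $I_k'\times J_l'$ a \emph{quiet block} if $|I_k'|>a/2$ and $|J_l'|>b/2$, where primes denote the final survivors. On such a block, the two-way analysis of variance writes the sum of squares of $\bM$ about its mean as
\begin{equation}\label{eq:anova}
R_{kl}+C_{kl}+F_{kl}.
\end{equation}
The three terms are the row effect, the column effect and the interaction. For $i,i'\in I_k'$, put $\Delta_j^{ii'}=|M_{ij}-M_{i'j}|$ and $r_{ii'}=\sum_{j\in J_l'}\Delta_j^{ii'}$. The difference of two rows has constant sign, so
\begin{equation}\label{eq:RF}
R_{kl}=\frac1{2|I_k'||J_l'|}\sum_{i,i'\in I_k'}r_{ii'}^2,\qquad
F_{kl}=\frac1{2|I_k'|}\sum_{i,i'\in I_k'}\sum_{j\in J_l'}\Bigl(\Delta_j^{ii'}-\frac{r_{ii'}}{|J_l'|}\Bigr)^2,
\end{equation}
and $C_{kl}$ is the transposed version of $R_{kl}$. All three are set to zero for blocks that are not quiet.

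We use twice the following fact. If $x_j\ge0$ have mean $\bar x$ under weights $\omega_j>0$, then
\begin{equation}\label{eq:var}
\sum_j\omega_j(x_j-\bar x)^2=\sum_j\omega_jx_j(x_j-\bar x)\le\operatorname{range}(x)\sum_j\omega_jx_j .
\end{equation}

\subsection{Main effects}

\begin{lemma}\label{lem:main}
For every pair of classes, $\sum_{k,l}(R_{kl}+C_{kl})=\tO(n)$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $R_{kl}$.

\emph{Step 1: the size of $\mathcal V_k$.} If $|V|\le s_0$, the coefficient matrix of $\widehat D_k(V)$ has squared Frobenius norm at most $8\min(a,b)^2s_0/(ab)\le8$. Its error is therefore at most $3L$. Thus $D_k(V)>L\ge1$ for heavy intervals and $D_k(V)\le7L$ for light ones. The bisection has at most $H$ generations, and the intervals of one generation are disjoint. Hence $|\mathcal V_k|\le1+2HD_k([q])$, and \eqref{eq:tele} gives $\sum_k|\mathcal V_k|\le n+8Hn$. By Lemma~\ref{lem:refresh},
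\begin{equation}\label{eq:Gsum}
\sum_k\Gamma_k(I_k')=\tO(n).
\end{equation}

\emph{Step 2: the approximation error.} Fix $i,i'\in I_k'$, and let $x_l$ be the average of $|M_{ij}-M_{i'j}|$ over $j\in J_l$. Then $0\le x_l\le d_{kl}$. Moreover, $(x_l)$ is a difference of two nondecreasing sequences in $[0,1]$, so its ranges over disjoint intervals sum to at most $2$. For an interval $V$ of the final partition, deleted or not, let $\bar x_V$ be the mean with weights $|J_l|$. We have
\[
\sum_{l\in V}|J_l|x_l^2=|J_V|\bar x_V^2+\sum_{l\in V}|J_l|(x_l-\bar x_V)^2 .
\]
The last sum vanishes if $|V|=1$. Otherwise $V$ is light and $a>b$, so \eqref{eq:var} bounds it by $7L$ times the range of $x$ on $V$. These terms total at most $14L$.

The terms $|J_V|\bar x_V^2$ with $V\in\mathcal V_k$ sum to $\|\bz_i-\bz_{i'}\|_2^2$. For a deleted $V$, we use $|J_V|\ge s_0b/2$ and $s_0\min(a,b)=a$ to get
\[
|J_V|\bar x_V^2\le\frac{2b}{s_0}\Bigl(\sum_{l\in V}d_{kl}\Bigr)^2\le\frac{14Lb}{a}\sum_{l\in V}d_{kl}.
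\]
Altogether,
\begin{equation}\label{eq:pair}
\sum_l|J_l|x_l^2\le\|\bz_i-\bz_{i'}\|_2^2+14L+\frac{14Lb}{a}\sum_ld_{kl}.
\end{equation}

\emph{Step 3: assembly.} On a quiet block, $r_{ii'}\le|J_l|x_l$ and $|J_l'|\ge|J_l|/2$. By \eqref{eq:RF} and \eqref{eq:pair},
\[
\sum_lR_{kl}\le2\Gamma_k(I_k')+14La+14Lb\sum_ld_{kl}.
\]
Sum over $k$ and apply \eqref{eq:tele} and \eqref{eq:Gsum}.
\end{proof}

\subsection{The interaction}

On a quiet block, let $\phi_{kl}$ be the range of the row sums and $\chi_{kl}$ the range of the column sums. Set both to zero for other blocks.

\begin{lemma}\label{lem:product}
We have $F_{kl}\le\phi_{kl}\chi_{kl}$ and $F_{kl}\le(2b\,h_{kl}\,\chi_{kl}R_{kl})^{1/2}$.
\end{lemma}

\begin{proof}
Let $g_i$ be the range of row $i$ on $J_l'$. Every row attains its maximum in the top column of the block and its minimum in the bottom column. Hence $\sum_{i\in I_k'}g_i=\chi_{kl}$. Also $g_i\le h_{kl}$, and the range of $\Delta^{ii'}$ is at most $g_i+g_{i'}$. By \eqref{eq:RF} and \eqref{eq:var},
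\[
F_{kl}\le\frac1{|I_k'|}\sum_{i,i'\in I_k'}g_ir_{ii'} .
\]
The first claim follows from $r_{ii'}\le\phi_{kl}$. For the second, Cauchy--Schwarz bounds the square of the right side by
\[
\Bigl(\sum_ig_i^2\Bigr)\frac1{|I_k'|}\sum_{i,i'}r_{ii'}^2\le h_{kl}\chi_{kl}\cdot2bR_{kl}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:inter}
For every pair of classes, $\sum_{k,l}F_{kl}=\tO(n^{9/8})$.
\end{lemma}

\begin{proof}
The interaction and the layers are unchanged by transposition, so we may assume $a\le b$. By \eqref{eq:conc}, $|\widehat h_{kl}-h_{kl}|\le\eta$. If $t\ge2\eta$ and $t\le\widehat h_{kl}<2t$, it follows that $t/2\le h_{kl}\le3t$, and in particular $t\le2$. Thus a block in no layer has $\widehat h_{kl}<2\eta$.

\emph{Blocks in no layer.} Here $\chi_{kl}\le ah_{kl}\le3a\eta\le12L$. The ranges of one column over the ordered row clusters sum to at most one, so $\sum_{k,l}\phi_{kl}\le n$. By Lemma~\ref{lem:product}, these blocks contribute at most $12Ln$.

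\emph{Blocks in a layer $\mathcal B_t$.} Put $\kappa=\min(n/b,1/t)$. By \eqref{eq:tele},
\[
|\mathcal B_t|\le\min\{pq,\,4(p+q)/t\}\le16n\kappa/a .
\]
Apply Lemma~\ref{lem:valid} to $I_k$ and the normalized indicator of $J_l$. This gives $\phi_{kl}\le8L\sqrt b$. Next apply it to the column cluster $J_l$ and its fixed weight for this layer. If $N_l$ is the number of $k$ with $(k,l)\in\mathcal B_t$, the sum of $\chi_{kl}$ over those $k$ is at most $8L\sqrt{aN_l}$. In both applications, restricting a sum to the survivors on the other side only removes nonnegative terms. Therefore
\[
\sum_{\mathcal B_t}\chi_{kl}\le8L\sqrt{aq|\mathcal B_t|}=\tO\bigl(n\sqrt{\kappa/b}\bigr).
\]
The two bounds of Lemma~\ref{lem:product}, together with Cauchy--Schwarz and Lemma~\ref{lem:main}, now give
\[
\sum_{\mathcal B_t}F_{kl}=\tO(n\kappa^{1/2})
\qquad\text{and}\qquad
\sum_{\mathcal B_t}F_{kl}\le\Bigl(6bt\sum_{\mathcal B_t}\chi_{kl}\sum_{\mathcal B_t}R_{kl}\Bigr)^{1/2}=\tO\bigl(n(bt^2\kappa)^{1/4}\bigr).
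\]
The geometric mean of the two rates is $n\{(b\kappa)(t\kappa)^2\}^{1/8}$. It is at most $n^{9/8}$ because $b\kappa\le n$ and $t\kappa\le1$. There are $O(\log n)$ layers, which completes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:upper}}\label{app:upper}

\emph{Step 1: every entry is filled.} A cluster gains no members after it is formed. If a row is not quiet in a round, then either it moves or the scale of its cluster decreases. It moves at most $H-1$ times, and at each of its at most $H$ addresses the scale decreases at most $H-1$ times. So a row fails to be quiet in at most $H^2-1$ rounds, and the same holds for a column. Among $2H^2$ rounds, every row and column are therefore quiet together at least once.

\emph{Step 2: one denoising step.} Fix a round and a pair of classes. Let $\bM'$ be the mean of the padded array in Step 4 of the algorithm. Let $\overline\bM$ be obtained from it by replacing each quiet block by its average. By \eqref{eq:anova} and Lemmas~\ref{lem:main} and~\ref{lem:inter},
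\[
\|\bM'-\overline\bM\|_\F^2=\tO(n^{9/8}).
\]
Write $\theta_\psi$ and $\bar\theta_\psi$ for the Haar coefficients of $\bM'$ and $\overline\bM$. The matrix $\overline\bM$ is nondecreasing in both indices, so its ranges on the dyadic squares of side $s$ sum to at most $2n/s$, by telescoping along diagonals. Each such square carries three coefficients, each at most $s$ times the range in absolute value. Including the constant basis element, $\sum_\psi|\bar\theta_\psi|\le6nH$.

By \eqref{eq:conc}, each coefficient is observed with error at most $L$. After thresholding at $2L$, its error is at most $3\min(|\theta_\psi|,L)$. The total squared error is thus at most
\[
9\sum_\psi\min(\theta_\psi^2,L^2)\le18\|\bM'-\overline\bM\|_\F^2+18L\sum_\psi|\bar\theta_\psi|=\tO(n^{9/8}).
\]

\emph{Step 3: assembly.} Clipping does not increase the error. There are $O(H^2)$ rounds and $O(H^8)$ pairs of classes in each. Summing Step 2 over all of them proves the theorem. \qed

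\section{Construction of the Prior}\label{app:prior}

Let $r=\lfloor(n/2)^{1/319}\rfloor$ and set
\[
G=r^{12},\quad a=r^{307},\quad\epsilon=r^{-144},\quad\rho=r^{-6},\quad
h=\frac1{60G},\quad\alpha=\frac{\epsilon^{3/2}}{20},\quad U=G\epsilon^{3/2}.
\]
These values satisfy
\begin{equation}\label{eq:par}
G\rho^2=1,\qquad a\epsilon^2=r^{19},\qquad h^2\le r^{-24},\qquad aG^2U^2=r^{-77}.
\end{equation}
Designate $N=aG=r^{319}$ items as \emph{row items} and $N$ others as \emph{column items}. Divide each set into $G$ fixed groups of size $a$, numbered by $[G]$. Any remaining items are dummies. A \emph{block} is a pair of a row group and a column group, and a \emph{cell} is a pair of a row item and a column item.

Draw the following variables independently.
\begin{itemize}
\item Each block $(g,g')$ has an indicator $\delta_{gg'}\sim\mathrm{Bernoulli}(\rho)$.
\item Each row or column item $i$ has a uniform sign $\xi_i\in\{\pm1\}$.
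\item Each such item has a type $t_i$. With probability $2\epsilon$ it equals $4G+1$, and the item is called \emph{extreme}. Otherwise it is uniform on $[4G]$.
\end{itemize}
Put $\sigma_i=\xi_i$ for extreme items and $\sigma_i=0$ for the others.

We next define the nuisance component. For $\mathbf d\in\{0,1\}^G$, let
\[
\mathbf q=(8G+1)\alpha\one+h\epsilon\mathbf d,\qquad
\mathbf S=\Bigl\{\mathbf I_G-\frac{2\epsilon G}{(1-2\epsilon)\alpha^2}\mathbf q\mathbf q^\top\Bigr\}^{1/2}.
\]
The square root exists because $2\epsilon G\|\mathbf q\|_2^2/\alpha^2\le324\epsilon G^4+4/9<1-2\epsilon$. Its entries lie in $[-1,1]$, since $\|\mathbf S\|_2\le1$. Let $s_1,s_2,\dots$ repeat the pattern $1,-1,-1,1$, let $\mathbf S_l$ be the $l$th column of $\mathbf S$, and define
\[
\bu(t;\mathbf d)=\alpha\bigl(2t\one+s_t\mathbf S_{\lceil t/4\rceil}\bigr)\quad(t\in[4G]),\qquad
\bu(4G+1;\mathbf d)=(8G+1)\alpha\one .
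\]
These vectors are positive and coordinatewise nondecreasing in $t$.

For a row item $i$ in group $g$ and a column item $j$ in group $g'$, set
\begin{align*}
P_{ij}&=h\,\delta_{gg'}\,\sigma_i\,1\{\sigma_i=\sigma_j\},\\
Q_{ij}&=\xi_i[\bu(t_i;\delta_{g\cdot})]_{g'}+\xi_j[\bu(t_j;\delta_{\cdot g'})]_g,\\
M_{ij}&=\tfrac12+3h(g+g')+X_{ij},\qquad X_{ij}=P_{ij}+Q_{ij},
\end{align*}
and $M_{ji}=1-M_{ij}$. Note that $|Q_{ij}|\le U$. Two row items, two column items or two dummies are evenly matched, and a dummy always loses to a non-dummy.

The term $P$ places a raised corner and a lowered corner in each block with $\delta_{gg'}=1$. For intuition, a scoring step whose weight is supported on these blocks would separate the extreme rows with squared signal-to-noise ratio of order $G\rho\,a\epsilon^2h^2\asymp r$. The term $Q$ is too small to matter for the loss. Its purpose is to hide that weight.

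\begin{lemma}\label{lem:sst}
Almost surely $\bM\in\mathcal S_n$, and $1/2\le M_e\le3/4$ for every cell $e$.
\end{lemma}

\begin{proof}
The bounds follow from $|X_{ij}|\le h+U\le3h/2$. Order the row items by group, and within a group by $\xi_it_i$. Order the column items in the same way. Within a group, $\sigma_i$ and $\xi_i\bu(t_i;\cdot)$ are nondecreasing along this order. The function $\sigma1\{\sigma=\sigma'\}$ is nondecreasing in each argument on $\{-1,0,1\}^2$. Between groups, the increment $3h$ dominates any change in $X$. Hence $M_{ij}$ is nondecreasing in both orders.

Now rank the dummies lowest, then the column items in the reverse of their order, and then the row items in their order. The SST inequalities for two row items or two column items follow from the monotonicity just shown. For a row item and a column item they follow from $M_e\ge1/2$. Those involving a dummy are immediate.
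\end{proof}

\begin{lemma}\label{lem:mask}
If $e_1,\dots,e_k$ are distinct cells and $k\le3$, then $\E(X_{e_1}\cdots X_{e_k}\mid\delta)$ does not depend on $\delta$.
\end{lemma}

\begin{proof}
Reversing all signs $\xi$ sends $X$ to $-X$, so products of odd length have conditional mean zero. Two cells with no common item are conditionally independent, so their product also has conditional mean zero. By symmetry between rows and columns, it remains to treat cells $(i,j)$ and $(i,j')$ with $j\ne j'$.

Let $i$ be in group $g$ and put $\mathbf d=\delta_{g\cdot}$. Given $(\delta,\xi_i,t_i)$, the two entries are independent. Their conditional means are the coordinates of
\[
\boldsymbol\zeta=\xi_i\bu(t_i;\mathbf d)+h\epsilon\sigma_i\mathbf d
\]
indexed by the groups of $j$ and $j'$. If $i$ is extreme, then $\boldsymbol\zeta=\xi_i\mathbf q$. For the other types, the cross terms between $\one$ and $\mathbf S$ cancel, because $\sum_{t=4l-3}^{4l}ts_t=0$ for every $l$. With $c_G=(4G)^{-1}\sum_{t\le4G}(2t)^2$, we get
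\[
\E(\boldsymbol\zeta\boldsymbol\zeta^\top\mid\delta)
=(1-2\epsilon)\alpha^2\Bigl(c_G\one\one^\top+\frac{\mathbf S^2}{G}\Bigr)+2\epsilon\,\mathbf q\mathbf q^\top
=(1-2\epsilon)\alpha^2\Bigl(c_G\one\one^\top+\frac{\mathbf I_G}{G}\Bigr).\qedhere
\]
\end{proof}

\section{Cumulant Bounds}\label{app:lower}

The joint cumulant of bounded variables $Z_1,\dots,Z_k$ is
\begin{equation}\label{eq:cum}
\operatorname{cum}(Z_1,\dots,Z_k)=\sum_\pi(-1)^{|\pi|-1}(|\pi|-1)!\prod_{B\in\pi}\E\prod_{i\in B}Z_i,
\end{equation}
where $\pi$ runs over the partitions of $[k]$. It is multilinear, is unchanged by adding constants when $k\ge2$, and vanishes if the variables split into two independent nonempty families. By \eqref{eq:cum}, it also vanishes if all moments $\E\prod_{i\in B}Z_i$ factor across such a split.

\subsection{Reduction to cumulants}

The next lemma is a version of the bound of Schramm and Wein \cite{SW} for binary observations. We include the short proof.

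\begin{lemma}\label{lem:sw}
Let $x$ be bounded and let $p_1,\dots,p_K\in[1/2,3/4]$ be random. Given $(x,p)$, let $Y_c\sim\mathrm{Bernoulli}(p_c)$ be independent. For $S\subset[K]$ put $\kappa_S=\operatorname{cum}(x,(p_c)_{c\in S})$. Then every polynomial $f$ of degree at most $D$ satisfies
\[
\E\{f(Y)-x\}^2\ge\E x^2-\sum_{|S|\le D}6^{|S|}\kappa_S^2 .
\]
\end{lemma}

\begin{proof}
Generate $Y_c$ together with an auxiliary variable $\psi_c$, independently over $c$. With probability $1/2$ set $(Y_c,\psi_c)=(1,2)$, and with probability $1/4$ set $(Y_c,\psi_c)=(0,-4)$. Otherwise set $\psi_c=0$ and draw $Y_c\sim\mathrm{Bernoulli}(4p_c-2)$. Given $(x,p)$, the variables $Y_c$, $\psi_c$, $\psi_cY_c$ and $\psi_c^2$ have means $p_c$, $0$, $1$ and $6$.

Let $\Psi=\sum_{|S|\le D}\kappa_S\prod_{c\in S}\psi_c$. For $|B|\le D$, the moment--cumulant recursion gives
\[
\E\Bigl(x\prod_{c\in B}Y_c\Bigr)=\sum_{S\subset B}\kappa_S\,\E\prod_{c\in B\setminus S}p_c=\E\Bigl(\Psi\prod_{c\in B}Y_c\Bigr).
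\]
We may take $f$ multilinear, so $\E(xf)=\E(\Psi f)$. Therefore $\E(f-x)^2=\E(f-\Psi)^2+\E x^2-\E\Psi^2$. Finally, $\E\Psi^2=\sum_{|S|\le D}6^{|S|}\kappa_S^2$ by orthogonality.
\end{proof}

\subsection{Summing the cumulants}

\begin{lemma}\label{lem:count}
For every $k\ge1$,
\[
\sum_{e_1,\dots,e_k}\operatorname{cum}(P_{e_1},X_{e_2},\dots,X_{e_k})^2\le r^{31}\bigl(64k^8r^{-1/4}\bigr)^k,
\]
where the sum is over all sequences of cells, with repetitions allowed.
\end{lemma}

\begin{proof}
A sequence defines a bipartite multigraph $\mathcal H$ with $k$ edges on the items that it touches. A repeated cell counts as a cycle. Replacing each item by its group gives a multigraph $\overline{\mathcal H}$.

\emph{Step 1: small trees do not contribute.} Suppose that a component of $\mathcal H$ not containing $e_1$ is a tree with at most three edges. Given $\delta$, its variables are independent of the others. By Lemma~\ref{lem:mask}, all their subproducts have constant conditional means. The moments therefore factor, and the cumulant vanishes. We discard these sequences.

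\emph{Step 2: coloring.} For each remaining sequence, expand $X=P+Q$ by multilinearity. Each term colors the edges by $P$ or $Q$, with $e_1$ colored $P$. The squared cumulant is at most $2^k$ times the sum of the squared colored cumulants.

Let $k_P$ and $k_Q$ be the numbers of edges of each color. Let $v_P$ and $b_P$ be the numbers of distinct items and blocks touched by $P$-edges. A product of variables vanishes unless all items touched by its $P$-edges are extreme and all their blocks have $\delta=1$. There are at most $k^k$ partitions in \eqref{eq:cum}, each with a coefficient of size at most $k^k$. Hence a colored cumulant is at most
\begin{equation}\label{eq:col}
k^{2k}\,h^{k_P}U^{k_Q}(2\epsilon)^{v_P}\rho^{b_P}
\end{equation}
in absolute value.

Suppose that a component of $\overline{\mathcal H}$ contains neither $e_1$ nor a $Q$-edge. Its variables depend only on the signs and types in its own groups, and on the $\delta_{gg'}$ with both groups in the component. No other edge depends on any of these, so the colored cumulant vanishes. We may thus assume that $\overline{\mathcal H}$ has at most $1+k_Q$ components. It has at most $b_P+k_Q$ distinct edges, and so at most $1+b_P+2k_Q$ vertices.

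\emph{Step 3: counting.} The \emph{pattern} of a colored sequence records the colors, which endpoints coincide, and which endpoints share a group. There are at most $2^kk^{4k}$ patterns. A pattern with $v$ items is realized by at most $G^{1+b_P+2k_Q}a^v$ sequences. Multiply this by the square of \eqref{eq:col}, and use \eqref{eq:par} and $v_P\le2k$. The pattern contributes at most $16^kk^{4k}G\,\omega$, where
\[
\omega=r^{19v_P}\,a^{v-v_P-k_Q}\,r^{-24k_P}\,r^{-77k_Q}.
\]

\emph{Step 4: the weight of a component.} The weight $\omega$ is a product of the same expression over the components of $\mathcal H$. In this step, $k,k_P,k_Q,v,v_P$ refer to one component.

Suppose first that $k_P=0$, so that the component does not contain $e_1$. If it has a cycle, then $v\le k$ and its weight is at most $r^{-77k}$. If it is a tree, then $k\ge4$ by Step 1, and its weight is $r^{307-77k}\le r^{-k/4}$.

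Suppose next that its $P$-edges form $c\ge1$ connected pieces. Counting vertices within the pieces, and then after contracting each piece to a point, gives
\[
v_P\le k_P+c,\qquad v-v_P-k_Q\le1-c .
\]
Since $a\ge r^{19}$, the weight is at most $r^{19-5k_P-77k_Q}\le r^{19-5k}$. If the component has a cycle, then $v\le k$, so one of the two inequalities is strict and the weight is at most $r^{-5k}$. If it is a tree not containing $e_1$, then $k\ge4$ and $r^{19-5k}\le r^{-k/4}$.

Thus each component has weight at most $r^{-k/4}$, apart from an extra factor $r^{19}$ for the one containing $e_1$.

\emph{Step 5: assembly.} For the whole sequence, $G\omega\le r^{31}r^{-k/4}$. The remaining factors are $2^k$ from Step 2, $2^kk^{4k}$ for the number of patterns, and $16^kk^{4k}$ from Step 3. Their product is $(64k^8)^k$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:lower}}

Put $D=\lfloor n^{1/12000}\rfloor$, which bounds both the degree and the number of comparisons per pair. Outcomes of comparisons that do not belong to a cell are independent of the prior and of the other outcomes, so we condition on them. For a cell $e$ in block $(g,g')$, the difference
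\[
f_e=\widehat M_e-\tfrac12-3h(g+g')
\]
is then a polynomial of degree at most $D$ in the outcomes on cells.

By Lemma~\ref{lem:sst}, Lemma~\ref{lem:sw} applies to $f_e$ with $x=P_e$. A sequence of $k-1$ cells corresponds to at most $D^{k-1}$ choices of comparisons. Summing over $e$ and using Lemma~\ref{lem:count} gives
\[
\sum_e\E(f_e-P_e)^2\ge\sum_e\E P_e^2-r^{31}\sum_{k=1}^{D+1}\bigl\{384D(D+1)^8r^{-1/4}\bigr\}^k .
\]
We have $r^{1/4}\asymp n^{1/1276}$ and $9/12000<1/1276$. The expression in braces therefore tends to zero, and the last sum is at most one. Moreover,
\[
\sum_e\E P_e^2=2N^2h^2\epsilon^2\rho=\frac{r^{320}}{1800},\qquad
\sum_e\E Q_e^2\le N^2U^2=r^{230}.
\]
Since $\widehat M_e-M_e=f_e-P_e-Q_e$, we conclude that
\[
\E\|\widehat\bM-\bM\|_\F^2\ge\frac12\Bigl(\frac{r^{320}}{1800}-r^{31}\Bigr)-r^{230}\ge\frac{r^{320}}{4000}.
\]
Finally, $r^{320}\asymp n^{1+1/319}$, so the right side exceeds $n^{1+1/320}$ for all large $n$. \qed

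\end{document}
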